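\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ea}{e^{2\pi\alpha\ii}}
\newcommand{\pc}{\mathcal{PC}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Zk}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Top}{top}

\begin{document}
\title[Unique ergodicity for neutral polynomials]
{Unique ergodicity for polynomials with an irrationally neutral fixed point}
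\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37F50, Secondary: 37F10, 37E10}

\begin{abstract}
We show that an irrationally neutral fixed point of a polynomial, of any degree and any rotation
number, lies in an invariant continuum which reaches a critical point, on which the polynomial is
a homeomorphism, and whose boundary is \textit{uniquely ergodic}. Holomorphic Birkhoff averages
at the closest return times $q_n$ converge on it at the rate $q_n^{-1/2}$, uniformly in the
rotation number. This removes the high type condition and the restriction to degree two from a
theorem of Avila and Cheraghi. The proof rests on the a priori bounds of Dudko--Lyubich in degree
two, and of Dudko--Luo--Zhang in higher degree.
\end{abstract}

\maketitle
\renewcommand{\thethm}{\Alph{thm}}
\section*{Introduction}
This paper concerns the distribution of the orbits of a polynomial
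\begin{equation}\label{E:f}
f(z)=\ea z+a_2z^2+\dots+a_dz^d,\qquad a_d\neq0,\quad d\geq2,\quad
\alpha\in\RR\setminus\mathbb{Q},
\end{equation}
in the part of the plane that is governed by the neutral fixed point.

Let $\Delta(f)$ be the \textit{Siegel disk} of $f$ at $0$, with $\Delta(f)=\emptyset$ when $f$ is
not linearizable. The fixed point singles out an invariant probability $\mu_f$ on the Julia set
$J(f)$. It is the harmonic measure of $\Delta(f)$ seen from $0$ in the linearizable case, and the
Dirac mass at $0$ otherwise. Avila and Cheraghi \cite{AC} proved that for
$P_\alpha(z)=\ea z+z^2$, with $\alpha$ of \textit{high type}, this is the only invariant
probability on the postcritical set $\pc(P_\alpha)$. It then describes almost every orbit in the
Julia set, which may have positive area \cite{BC}. Their proof uses the Inou--Shishikura
renormalization, and so it is confined to one critical point and to a set of rotation numbers of
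measure zero.

In higher degree some critical orbits may have nothing to do with the fixed point, so the whole
postcritical set need not be uniquely ergodic. The relevant invariant set has to be found first.

\begin{thm}\label{T:main}
For every polynomial $f$ as in \eqref{E:f} there is a compact connected set $H\ni0$, with
connected complement, such that
\begin{itemize}
\item[(a)] $f:H\to H$ is a homeomorphism, and $\partial H$ contains a critical point of $f$;
\item[(b)] the interior of $H$ is $\Delta(f)$, and $\partial H\subset J(f)$;
\item[(c)] $f:\partial H\to\partial H$ is uniquely ergodic, with invariant probability $\mu_f$.
\end{itemize}
\end{thm}

Neutral cycles are covered by passing to an iterate. In degree two we obtain the theorem of
\cite{AC} with no arithmetic condition.

\begin{cor}\label{C:quadratic}
For every irrational $\alpha$, the map $P_\alpha:\pc(P_\alpha)\to\pc(P_\alpha)$ is uniquely
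ergodic, and Lebesgue almost every orbit in $J(P_\alpha)$ is equidistributed with respect to
$\mu_{P_\alpha}$. When $J(P_\alpha)$ has positive area, this is the unique physical measure of
$P_\alpha|J(P_\alpha)$.
\end{cor}

P\'erez-Marco has conjectured \cite[\S2]{PM18} that a rational map with a non-linearizable
irrationally neutral fixed point has a critical orbit which is equidistributed with respect to
the Dirac mass at that point. The first part of the next statement confirms this for polynomials.

\begin{cor}\label{C:critical}
Let $f$ be as in \eqref{E:f}.
\begin{itemize}
\item[(a)] There is a recurrent critical point $c\in J(f)$ such that
$\frac1N\sum_{j=0}^{N-1}\delta_{f^j(c)}\to\mu_f$.
\item[(b)] If $f$ is linearizable at $0$, then $f:\partial\Delta(f)\to\partial\Delta(f)$ is a
uniquely ergodic homeomorphism without periodic points, and $\cc\setminus\ol{\Delta(f)}$ is
connected.
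\end{itemize}
\end{cor}

All of this follows from two estimates. Let $q_0=1<q_1<\cdots$ be the closest return times of
the rotation by $\alpha$, and let $\rho(f)$ be the distance from $0$ to the nearest critical
point of $f$.

\begin{thm}\label{T:rates}
There are a constant $C$ and a sequence $\eps_n\to0$, depending only on $d$, for which the set
$H$ in Theorem~\ref{T:main} may be chosen as follows. It lies in $\ol{B(0,C\rho(f))}$, and for all
$z\in H$, $n\geq0$, and $\varphi$ holomorphic on $B(0,2C\rho(f))$,
\[
|f^{q_n}(z)-z|\leq\eps_n\,\rho(f),\qquad
\Big|\frac1{q_n}\sum_{j=0}^{q_n-1}\varphi(f^j(z))-\varphi(0)\Big|
\leq\frac{\sup|\varphi|}{\sqrt{q_n}}.
\]
\end{thm}

Several recent works come close to these statements. P\'erez-Marco \cite{PM26} proved the unique
ergodicity of the hedgehogs of arbitrary non-linearizable germs. There the map is univalent near
the hedgehog, so the result does not reach a critical point. Dudko and Lyubich \cite{DL}
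established a priori bounds for all neutral quadratic polynomials, and deduced the existence of a
set as in Theorem~\ref{T:main}(a), called the \textit{Mother Hedgehog}. Lim \cite{Lim} used these
bounds to show that $\pc(P_\alpha)$ always has zero area. Dudko, Luo and Zhang \cite{DLZ} extended
the bounds to \textit{Zakeri polynomials}, whose critical points all lie on the boundary of a
Siegel disk of bounded type. They obtained Mother Hedgehogs for the limits of such maps, and
stated the case of general polynomials as \cite[Conjecture~II]{DLZ}. Theorem~\ref{T:main}(a) is
the existence part of that conjecture. For almost every $\alpha$, Theorem~\ref{T:main} was known
with $H=\ol{\Delta(f)}$, because $\partial\Delta(f)$ is then a Jordan curve through a critical
point \cite{PZ,Zh12}.

We use \cite{DL} and \cite{DLZ} only through one bound on extremal widths,
Theorem~\ref{T:apriori} below. Our results in degree $d\geq3$ therefore depend on the recent
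preprint \cite{DLZ}, in the sense explained in the remark after that theorem. From this bound we
show that the return maps of a Zakeri polynomial extend from the Siegel disk to uniformly
quasiconformal homeomorphisms of the plane. This controls the Birkhoff sums on a curve which
surrounds the Siegel disk and is pinched along the critical orbits. A maximum principle in the
dynamical plane carries the estimates inside the curve. A second one, in the parameter space,
carries them to all polynomials.

The external circle map that we use comes from \cite{PM97}. Matching orbits on a surrounding
curve, and then applying the maximum principle and polynomial approximation, is the scheme of
\cite{PM26}. Section~\ref{S:distortion} is modeled on the real bounds of Herman and
\'Swi\k{a}tek for critical circle maps \cite{Sw}. The idea of pushing an extremal problem to the
Zakeri polynomials goes back to Shishikura and Zhang, see \cite{Zh12}, and was applied to the
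conformal radius by Buff, Ch\'eritat and Roesch \cite{BCR}.

We do not treat general rational maps or the uniqueness part of \cite[Conjecture~II]{DLZ}, and we
do not claim that the exponent $1/2$ is optimal.

\renewcommand{\thethm}{\thesection.\arabic{thm}}
\section{Zakeri polynomials and their external maps}\label{S:prelim}
\subsection{A priori bounds}
Let $\|x\|=\dist(x,\ZZ)$. Set $q_0=1$, let $q_{n+1}$ be the least positive integer with
$\|q_{n+1}\alpha\|<\|q_n\alpha\|$, and put $\theta_n=\|q_n\alpha\|$. Then
\[
\theta_0<\frac12,\qquad \theta_{n+2}<\frac{\theta_n}{2},\qquad
\frac1{2q_{n+1}}<\theta_n<\frac1{q_{n+1}}.
\]
Any $q_{n+1}$ consecutive points of an orbit of the rotation cut $\RR/\ZZ$ into arcs with lengths
in $[\theta_n,2\theta_n]$. We call $\alpha$ \textit{eventually golden} if all but finitely many of
its continued fraction entries equal $1$. Such numbers are dense and of bounded type.

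\begin{thm}[Shishikura, Zhang \cite{Zh11}]\label{T:Zhang}
Let $f$ be as in \eqref{E:f}, with $\alpha$ of bounded type. Then $\partial\Delta(f)$ is a
quasicircle through a critical point, with quasiconformal constant bounded in terms of $d$ and
$\alpha$.
\end{thm}

Such an $f$ is a \textit{Zakeri polynomial} if all its critical points in $\cc$ lie on
$\partial\Delta(f)$. This is automatic when $d=2$. The \textit{combinatorial length} of an arc
$I\subset\partial\Delta(f)$ is $\mu_f(I)$. We write $\lambda I$ for the arc with the same
combinatorial midpoint and $\lambda$ times the combinatorial length.

\begin{thm}[Dudko--Lyubich \cite{DL}, Dudko--Luo--Zhang \cite{DLZ}]\label{T:apriori}
For every $d\geq2$ there are an odd integer $\lambda\geq3$ and a constant $\mathbf K$ with the
following property. Let $f$ be a Zakeri polynomial of degree $d$ with eventually golden rotation
number, and let $I\subset\partial\Delta(f)$ be an arc of combinatorial length
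$\theta_n<1/\lambda$. Then the family of curves in $\hat\cc\setminus\ol{\Delta(f)}$ joining $I$ to
$\partial\Delta(f)\setminus\lambda I$ has extremal width at most $\mathbf K$.
\end{thm}

\begin{rem}
For $d=2$ this is \cite[Theorem~1.1]{DL}, with $\lambda=3$. For $d\geq3$ we take it from
\cite[Theorem~A]{DLZ}, which extends the bounds of \cite{DL} to Zakeri polynomials. That theorem
is worded in terms of pseudo-Siegel disks $\widehat Z^n\supset\ol{\Delta(f)}$ with uniform bounds
on all levels $\geq n$. The statement above is our transcription of the outer bound on level $n$
into the language of \cite{DL}, and not a quotation. We do not reprove it. What we prove is that
Theorem~\ref{T:apriori} in degree $d$, with any value of $\lambda$, implies all the results of the
introduction in degree $d$.
\end{rem}

Until the end of Section~\ref{S:geometry}, $f$ is a monic Zakeri polynomial of degree $d$ with
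eventually golden rotation number. \textit{All constants, including those implicit in $\lesssim$,
$\asymp$, ``bounded'' and ``uniformly'', depend only on $d$, unless we say otherwise.}

Put $K=\ol{\Delta(f)}$ and $\Omega=\cc\setminus K$. The filled Julia set is connected, contains
$0$ and has capacity one, so $K\subset\ol{B(0,4)}$. The product of the critical points has modulus
$1/d$, and hence $\rho(f)\asymp1$.

\subsection{The external map}
Let $\psi:\hat\cc\setminus\ol\DD\to\hat\cc\setminus K$ be a conformal isomorphism fixing $\infty$,
and set $\Psi(\zeta)=\psi(e^{-2\pi\ii\zeta})$. This extends to a covering map from the closed
upper half plane $\ol\HH$ onto $\ol\Omega$. The restriction of $f$ to $\partial K$ lifts to an
increasing homeomorphism $g$ of $\RR$, with
\[
f\circ\Psi=\Psi\circ g\ \text{ on }\RR,\qquad g(x+1)=g(x)+1.
\]
Let $\Cr\subset\RR$ be the preimage under $\Psi$ of the set of critical points of $f$. For an
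interval $T\subset\RR$ we denote its length by $|T|$ and its combinatorial length by $\nu(T)$.
Thus $\nu$ is the lift of $\mu_f$, and is invariant under $g$. Let $g_n$ be the integer translate
of $g^{q_n}$ which moves every point by the combinatorial distance $\theta_n$.

Set $\tau_n=4\lambda\theta_n$. Let $\ell_n(x)$ be the length of the interval with left endpoint
$x$ and combinatorial length $\tau_n$. Note that $\ell_n\lesssim1$.

\begin{lem}\label{L:real}
For all $n\geq0$ the following hold.
\begin{itemize}
\item[(a)] If $\tau_n\leq\nu(T)\leq A\tau_n$, and the combinatorial distance from $x$ to $T$ is at
most $A\tau_n$, then $|T|\asymp\ell_n(x)$, with constants depending also on $A$.
\item[(b)] If $\nu(T)\geq\tau_n$, then $|g_n^{\pm1}(T)|\asymp|T|$.
\item[(c)] There is a constant $\vartheta<1$ such that $|T|\lesssim\vartheta^j|T'|$ whenever
$T\subset T'$, $\nu(T)\leq\tau_{n+j}$ and $\nu(T')\geq\tau_n$.
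\end{itemize}
\end{lem}

\begin{proof}
First note that $|g(T)|\leq d\,|T|$ for every interval $T$. Indeed, if $|T|<1$, the harmonic
measure of $\Psi(T)$ seen from $\infty$ is $|T|$ in $\hat\cc\setminus K$, and is $|g(T)|/d$ in the
smaller domain $\hat\cc\setminus f^{-1}(K)$.

For (a) it is enough to compare two adjacent intervals $T,T'$ of combinatorial length $\tau_n$.
This is trivial if $\tau_n\geq1$, so assume $\lambda\theta_n<1/4$. Let $\nu(I)=\theta_n$, let $L$
be either component of $\lambda I\setminus I$, and let $J$ be the complement of $\lambda I$ in
$\RR/\ZZ$. The least $i\geq1$ with $i\theta_0\geq\lambda\theta_n$ satisfies $i\leq\lambda$ and
$i\theta_0<1/2$. So $g^{-i}(I)\subset J$ modulo $\ZZ$, and $|J|\geq d^{-\lambda}|I|$. The
semicircles centered at the midpoint of $L$ which join $I$ to $J$ form a family of width
\[
\frac1\pi\log\Big(1+\frac{2\min(|I|,|J|)}{|L|}\Big).
\]
By Theorem~\ref{T:apriori}, $|L|\gtrsim|I|$. Hence, on each side of $I$, one of the next
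$(\lambda-1)/2$ intervals of combinatorial length $\theta_n$ has length $\gtrsim|I|$. Cut $T$ and
$T'$ into $4\lambda$ such intervals each, start from the longest one in $T$, and repeat this step
in the direction of $T'$. After at most $4\lambda$ steps we are in $T'$. So $|T'|\gtrsim|T|$, and
(a) follows by symmetry.

In (b), each of $T$ and $g_n^{\pm1}(T)$ lies in the union of the other and an adjacent interval of
combinatorial length $\tau_n$, so (a) applies. For (c), let an interval of combinatorial length
$\tau_{l+4}<\tau_l/4$ lie in one of combinatorial length $\tau_l$. Then so does one of its two
neighbors of the same combinatorial length. By (a), the smaller interval takes up at most a fixed
fraction, less than one, of the larger. Apply this to a nest of intervals between $T$ and $T'$.
\end{proof}

We say that two points of $\HH$ are \textit{near} each other if they are at bounded distance in
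the metric $|d\zeta|/\min(\Im\zeta,1)$. Let $s(\zeta)=\dist(\Psi(\zeta),K)$. By Koebe's theorem,
this metric is comparable to the pull back of $|dz|/\dist(z,K)$ under $\Psi$. In particular,
\begin{equation}\label{E:near}
\zeta'\text{ near }\zeta\quad\Longrightarrow\quad
s(\zeta')\asymp s(\zeta)\ \text{ and }\ |\Psi(\zeta')-\Psi(\zeta)|\lesssim s(\zeta).
\end{equation}
For $\zeta=x+\ii y\in\HH$ let $I(\zeta)=[x-y,x+y]$, and write $\zeta=\Top I(\zeta)$. Two intervals
of bounded length have their tops near each other exactly when both are comparable in length to
the interval that they span.

\subsection{Inverse branches}
For $j\geq1$ let $V_j=\bigcup_{i=1}^{j}g^i(\Cr)$. Then $\Psi(V_j)$ is the set of critical values
of $f^j$. For an open interval $T$ put $\cc_T=(\cc\setminus\RR)\cup T$.

\begin{lem}\label{L:branches}
Fix $j\geq1$. For every open interval $T$ disjoint from $V_j$, the map $g^{-j}|T$ extends to a
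univalent map $\Gamma_T$ on $\cc_T$, symmetric with respect to $\RR$, such that
$\Gamma_T(\HH)\subset\HH$ and $f^j\circ\Psi\circ\Gamma_T=\Psi$ on $\HH$. Moreover:
\begin{itemize}
\item[(a)] If $\zeta=x+\ii y$, with $x\in T$ and $0<2y\leq\dist(x,\partial T)$, then
$\Gamma_T(\zeta)$ is near $\Top g^{-j}(I(\zeta))$.
\item[(b)] Suppose that two such intervals $T_-,T_+$ span an interval of length less than one, and
are separated by a point $v\in V_j$. Then $\Psi\circ\Gamma_{T_-}$ and $\Psi\circ\Gamma_{T_+}$
differ at every point of $\HH$.
\end{itemize}
\end{lem}

\begin{proof}
The set $\HH\cup T$ is simply connected, and its image under $\Psi$ contains no critical value of
$f^j$. Also, $f^{-j}(\Omega)\subset\Omega$. So $\Psi$ lifts first under $f^j$ and then under
$\Psi$ to a map $\Gamma_T$ which extends $g^{-j}|T$ and sends $\HH$ into itself. If
$\Gamma_T(\zeta)=\Gamma_T(\zeta')$, then $\zeta'-\zeta$ is an integer, and it is a period of
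$\Gamma_T|\HH$ by the uniqueness of lifts. Since $f^j$ has local degree $d^j$ at $\infty$, we have
$\Gamma_T(\zeta+d^j)=\Gamma_T(\zeta)+1$ on $\HH$. Hence $\zeta'=\zeta$. Reflection gives the
univalent map on $\cc_T$, and (a) is Koebe's theorem on $B(x,2y)$.

If (b) fails, the two lifts agree on all of $\HH$. Join $a\in T_-$ to $b\in T_+$ by a semicircle
$\sigma$ in $\HH$, and join $\Psi(a)$ to $\Psi(b)$ by a crosscut $\beta$ of $\Delta(f)$. The Jordan
curve $\Sigma=\Psi(\sigma)\cup\beta$ surrounds $\Psi(v)$. It is the homeomorphic image under $f^j$
of the closed curve $\Sigma'=\Psi(\Gamma_{T_+}(\sigma))\cup(f|K)^{-j}(\beta)$. So $f^j$ maps the
inside of $\Sigma'$ conformally onto the inside of $\Sigma$. The inverse agrees with $(f|K)^{-j}$
along $\beta$, and hence on the part of $K$ inside $\Sigma$. This is impossible, because
$(f|K)^{-j}(\Psi(v))$ is a critical point of $f^j$.
\end{proof}

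\section{Distortion of the iterates}\label{S:distortion}
\subsection{Consecutive scales at the critical orbits}
The ratio $\ell_{n+1}/\ell_n$ can be very small when $\theta_{n+1}/\theta_n$ is. The critical
points prevent this along their own orbits.

\begin{lem}\label{L:scales}
If $v\in g^i(\Cr)$ and $|i|\leq q_{n+1}$, then $\ell_{n+1}(v)\asymp\ell_n(v)$.
\end{lem}

\begin{proof}
Put $q=q_{n+1}$ and $h=g_{n+1}$. By Lemma~\ref{L:real}(a) we may replace $v$ by $h(v)$ or
$h^2(v)$, and so assume that $v\in V_q$. Translate the coordinate so that $v=0$.

By Lemma~\ref{L:real}(a) there is a constant $C$ with the following two properties. The interval
$|x|\leq\ell_n(0)/C$ has length less than one and lies within combinatorial distance $\tau_n$ of
$0$, so it contains a bounded number of points of $V_q$. For $|x|\geq C\ell_{n+1}(0)$, the
combinatorial distance from $x$ to $0$ is at least $2\tau_{n+1}$, so that
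\begin{equation}\label{E:linear}
h^{\pm1}(x)/x\asymp1 .
\end{equation}
Let $A$ be large. If $\ell_n(0)/\ell_{n+1}(0)$ exceeds a constant depending on $A$ and $d$, there
is an interval
\[
T_+=(r,Ar)\subset\big(C\ell_{n+1}(0),\,\ell_n(0)/C\big)
\]
such that neither $T_+$ nor $T_-=-T_+$ meets $V_q$. It is enough to show that this forces $A$ to
be bounded.

Let $\Gamma_\pm$ be the extensions of $h^{-1}|T_\pm$ given by Lemma~\ref{L:branches}, and let
$U_\pm=\cc_{T_\pm}\cap B(0,1/2)$. The domains $\Gamma_+(U_+)$ and $\Gamma_-(U_-)$ are disjoint.
Indeed, an equality $\Gamma_+(\zeta)=\Gamma_-(\zeta')$ in $\HH$ gives $\Psi(\zeta)=\Psi(\zeta')$,
hence $\zeta=\zeta'$, which contradicts Lemma~\ref{L:branches}(b).

The conformal radius of $\cc\setminus(-\infty,0]$ at $x>0$ is $4x$. So, for large $A$ and
$A^{1/3}r\leq x\leq A^{2/3}r$, the conformal radius of $U_\pm$ at $\pm x$ is at least $3x$.
Lavrentiev's inequality \cite[Ch.~IV]{Go} says that the product of the conformal radii of two
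disjoint simply connected domains, at points $z_1$ and $z_2$, is at most $|z_1-z_2|^2$. Apply it
at the points $\pm a$, for those $a>0$ for which $h(a)$ and $-h(-a)$ lie in the above range. We
get
\[
\frac{3h(a)}{h'(a)}\cdot\frac{3|h(-a)|}{h'(-a)}\leq4a^2 .
\]
By the inequality of arithmetic and geometric means,
\[
a\,\frac{d}{da}\log|h(a)h(-a)|=\frac{ah'(a)}{h(a)}+\frac{ah'(-a)}{|h(-a)|}\geq3 .
\]
By \eqref{E:linear}, $\log a$ ranges over an interval of length at least $\frac13\log A-O(1)$, on
which $|h(a)h(-a)|\asymp a^2$. Therefore $A$ is bounded.
\end{proof}

\subsection{Quasisymmetry}
An increasing map is \textit{$M$-quasisymmetric} on an interval if it sends adjacent subintervals
of equal length to intervals whose lengths have ratio at most $M$. The inverse is then
quasisymmetric on the image, with a constant depending only on $M$.

\begin{propo}\label{P:qs}
For all $n\geq0$:
\begin{itemize}
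\item[(a)] the maps $g^j$, $|j|\leq q_{n+1}$, are uniformly quasisymmetric on every interval of
combinatorial length at most $2\tau_n$;
\item[(b)] $g_n$ is uniformly quasisymmetric on $\RR$. In particular, so is $g$.
\end{itemize}
\end{propo}

\begin{proof}
{\em Part (a).} It is enough to consider $\phi=g^{-j}$ with $1\leq j\leq q_{n+1}$. Put
$V=V_{q_{n+1}}$. Let $v\in V$, let $x\neq v$ be at combinatorial distance at most $3\tau_n$ from
$v$, and let $l\geq n$ be the least index for which this distance is at least $\tau_l$. By
Lemmas~\ref{L:real}(a) and \ref{L:scales},
\[
|x-v|\asymp\ell_l(v),\qquad|\phi(x)-\phi(v)|\asymp\ell_l(\phi(v)).
\]
By Lemmas~\ref{L:real}(c) and \ref{L:scales}, both sequences on the right decrease in $l\geq n$ at
a rate between two fixed geometric rates. So there is a homeomorphism $\eta$ of $[0,\infty)$,
depending only on $d$, such that for any two such points $x,x'$,
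\begin{equation}\label{E:centered}
\frac{|\phi(x')-\phi(v)|}{|\phi(x)-\phi(v)|}\leq\eta\Big(\frac{|x'-v|}{|x-v|}\Big).
\end{equation}

Let $\nu(T)\leq2\tau_n$, and let $T'$ be one of the two halves of $T$. We must show that
$|\phi(T)|\lesssim|\phi(T')|$. As $T$ contains a bounded number of points of $V$, there is an
interval of length $\asymp|T|$ in $T'\setminus V$. Let $x$ be its midpoint, let $v\in V$ be
closest to $x$, and put $r=|x-v|\gtrsim|T|$. By Lemma~\ref{L:branches}, $\phi$ extends univalently
to $B(x,r)$, so $|\phi(T')|\gtrsim\phi'(x)|T|$.

If $r\geq2|T|$, Koebe's theorem also gives $|\phi(T)|\lesssim\phi'(x)|T|$. If $r<2|T|$, fix
$t\in(0,1)$ with $\eta(t)\leq1/2$, and let $x'=v+t(x-v)$. All of $T$ is within combinatorial
distance $2\tau_n+2\theta_n\leq3\tau_n$ of $v$. Using \eqref{E:centered} twice and then Koebe's
theorem,
\[
|\phi(T)|\lesssim|\phi(x)-\phi(v)|\leq2|\phi(x)-\phi(x')|\lesssim\phi'(x)|T| .
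\]

{\em Part (b).} Let $T_1,T_2$ be adjacent intervals of equal length, with
$\nu(T_1)\leq\nu(T_2)$. If $\nu(T_2)\leq\tau_n$ use part (a), and if $\nu(T_1)\geq\tau_n$ use
Lemma~\ref{L:real}(b). Otherwise enlarge $T_1$ to an interval $T$ with $\nu(T)=\tau_n$. By
Lemma~\ref{L:real}(a), $|T|\lesssim|T_2|=|T_1|$. Then part (a) and Lemma~\ref{L:real}(b) give
\[
|g_n(T_1)|\asymp|g_n(T)|\asymp|T|\asymp|T_2|\asymp|g_n(T_2)|.\qedhere
\]
\end{proof}

\subsection{Quasiconformal extensions}
Let $h$ be an increasing homeomorphism of $\RR$ which commutes with $x\mapsto x+1$. Its
Beurling--Ahlfors extension \cite[Ch.~IV]{Ah},
\[
\tilde h(x+\ii y)=\frac12\int_{-1}^1h(x+ty)\,dt+\ii\int_0^1\big(h(x+ty)-h(x-ty)\big)\,dt,
\]
is a homeomorphism of $\ol\HH$ which commutes with the same translation. If $h$ is uniformly
quasisymmetric on $I(\zeta)$, then the dilatation of $\tilde h$ at $\zeta$ is bounded, and
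\begin{equation}\label{E:BA}
\tilde h(\zeta)\ \text{ is near }\ \Top h(I(\zeta)).
\end{equation}
If $h$ is uniformly quasisymmetric on $\RR$, it follows that $\tilde h^{-1}(\zeta)$ is near
$\Top h^{-1}(I(\zeta))$, and that $\tilde h^{\pm1}$ send near points to near points.

For $j\in\ZZ$ define a homeomorphism $F_j$ of $\cc$ as $(f|K)^j$ on $K$, and as
$\Psi\circ\tilde h\circ\Psi^{-1}$, with $h=g^j$, on $\Omega$. Consider the open neighborhoods of
$K$
\[
W_n=K\cup\Psi\big(\{\zeta\in\HH\mid\nu(I(\zeta))<\tau_n\}\big),\qquad n\geq0.
\]
They have bounded diameter. A quasicircle, whatever its constant, is removable for quasiconformal
maps and has zero area. So Proposition~\ref{P:qs} has the following consequence.

\begin{cor}\label{C:qc}
For $|j|\leq q_{n+1}$, the map $F_j$ is uniformly quasiconformal on $W_n$. The maps $F_{q_n}$ are
uniformly quasiconformal on $\cc$.
\end{cor}

We shall use the standard fact that a quasiconformal map of $\cc$ is quasisymmetric, and that a
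quasiconformal embedding of a disk $B(z,2r)$ in $\cc$ is quasisymmetric on $B(z,r)$, with bounds
depending only on the dilatation.

\section{Geometry along the critical orbits}\label{S:geometry}
The goal of this section is the following estimate.

\begin{propo}\label{P:Zakeri}
There are a constant $C$ and a sequence $\eps_n\to0$, depending only on $d$, such that for all
$z\in\ol{\Delta(f)}$, $n\geq0$ and $p\geq1$,
\begin{equation}\label{E:main}
|f^{q_n}(z)-z|\leq\eps_n\,\rho(f),\qquad
\Big|\sum_{j=0}^{q_n-1}\big(f^j(z)\big)^p\Big|\leq\big(C\rho(f)\big)^p\sqrt{q_n}.
\end{equation}
\end{propo}

These inequalities are invariant under linear conjugacy, so it does not matter that $f$ is monic.

\subsection{Separation of the levels}
A priori, $\Omega$ might fold in such a way that a point of a deep level lies close, in the plane,
to a point of a shallow level. We first rule this out.

\begin{lem}\label{L:room}
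For every $A\geq1$ there is $\kappa=\kappa(A,d)$ such that, for all $n\geq0$ and $\zeta\in\HH$,
\[
\nu(I(\zeta))\leq\tau_{n+\kappa}\quad\Longrightarrow\quad
B\big(\Psi(\zeta),A\,s(\zeta)\big)\subset W_n .
\]
\end{lem}

\begin{proof}
In this proof constants may depend on $A$. Put $z=\Psi(\zeta)$ and $s=s(\zeta)$, and suppose that
$z'=\Psi(\zeta')\in B(z,As)\setminus W_n$. Every point $\xi$ on the vertical ray above $\zeta'$
has $\nu(I(\xi))\geq\tau_n$. Let $l\geq n$. By Lemma~\ref{L:real}(b) and \eqref{E:BA}, the points
$\tilde g_l^{\pm1}(\xi)$ are near $\xi$. So, by \eqref{E:near},
\[
|F_{q_l}^{\pm1}(w)-w|\lesssim\dist(w,K)
\]
for all $w$ on a curve from $z'$ to $\infty$. Choose $z''$ on this curve with $|z''-z'|=s$. Both
$F_{q_l}$ and its inverse move $z'$ and $z''$ by $O(s)$. By Corollary~\ref{C:qc}, in the
coordinate $(w-z)/s$ these maps and their inverses are uniformly bounded and equicontinuous on
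compact sets. Hence $|F_{q_l}(z)-z|\lesssim s$, and $F_{q_l}(B(z,s/2))$ contains a disk of radius
$\asymp s$ about $F_{q_l}(z)$.

By the pigeonhole principle there are $N=N(A,d)$ and $l<l'$ in $\{n,n+2,\dots,n+2N\}$ with
$F_{q_l}^{-1}(F_{q_{l'}}(z))\in B(z,s/2)$. Then an integer translate of
$\tilde g_l^{-1}(\tilde g_{l'}(\zeta))$ is near $\zeta$. By \eqref{E:BA}, the interval $I(\zeta)$
and an integer translate of $g_l^{-1}(g_{l'}(I(\zeta)))$ span an interval $T$ with
$|T|\lesssim|I(\zeta)|$. On the other hand $\theta_{l'}<\theta_l/2<1/4$, so
\[
\nu(T)\geq\|(q_{l'}-q_l)\alpha\|\geq\theta_l/2\geq\tau_{n+N'}
\]
for some $N'=N'(A,d)$. Lemma~\ref{L:real}(c) gives $|I(\zeta)|\lesssim\vartheta^{\kappa-N'}|T|$.
This is a contradiction when $\kappa$ is large.
\end{proof}

\subsection{Accesses to the critical orbits}

\begin{lem}\label{L:critical}
There is a constant $C_0\geq1$ such that, for $c\in\Cr$ and $\zeta=c+\ii y$ with $0<y\leq1$, the
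disk $B(\Psi(\zeta),C_0\,s(\zeta))$ contains a critical point of $f$.
\end{lem}

\begin{proof}
Let $v=g(c)$. As $V_1$ has fewer than $d$ points modulo $\ZZ$, there is $r<1/4$ with
$r\asymp|g(I(\zeta))|$ such that the intervals $T_\pm=v\pm(r,2r)$ do not meet $V_1$. Consider the
maps $\Gamma_{T_\pm}$ for $j=1$. By Lemma~\ref{L:branches}(a) and the quasisymmetry of $g$, the
points $\Gamma_{T_\pm}(v\pm3r/2+\ii r/4)$ are near $\zeta$. By the Schwarz--Pick lemma, so are the
points $\Gamma_{T_\pm}(v+\ii r)$. The images $z_\pm$ of the latter under $\Psi$ satisfy
$|z_\pm-\Psi(\zeta)|\lesssim s(\zeta)$ and $f(z_+)=f(z_-)$. They are distinct by
Lemma~\ref{L:branches}(b). By the Grace--Heawood theorem \cite[\S23]{Ma}, $f$ has a critical point
within distance $\frac12|z_+-z_-|\cot(\pi/d)$ of $(z_++z_-)/2$.
\end{proof}

For $x\in\RR$ let $\gamma_n(x)$ be the image under $\Psi$ of the segment from $x$ to
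$x+\ii\ell_n(x)$, and define
\[
r_n(x)=\max_{w\in\gamma_n(x)}\dist(w,K).
\]
In general $\gamma_n(x)$ may run down a long narrow fjord. This does not happen along the critical
orbits.

\begin{lem}\label{L:tail}
If $x\in g^j(\Cr)$ and $|j|\leq q_{n+1}$, then $\operatorname{diam}\gamma_n(x)\lesssim r_n(x)$.
\end{lem}

\begin{proof}
Write $h=g^j$ and $x=h(c)$, with $c\in\Cr$. Take $\kappa$ from Lemma~\ref{L:room} for $A=2C_0$,
large enough that $\tau_\kappa<1$. Define $y_0$ by $\nu(I(c+\ii y_0))=\tau_{n+\kappa}$. Let
$\zeta=c+\ii y$ with $0<y\leq y_0$, and put $z=\Psi(\zeta)$ and $s=s(\zeta)$.

By Lemma~\ref{L:room} and Corollary~\ref{C:qc}, $F_j$ is uniformly quasisymmetric on $B(z,C_0s)$.
This disk contains a critical point, and $F_j(B(z,s))\subset\Omega$. Therefore
\[
\dist(F_j(z),E)\lesssim\dist(F_j(z),K),
\]
where $E$ is the image under $F_j$ of the set of critical points of $f$.

Now $F_j(z)=\Psi(\tilde h(\zeta))$, and by \eqref{E:BA} the point $\tilde h(\zeta)$ is near
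$x+\ii t$, where $t=|h(I(\zeta))|$. As $y$ runs over $(0,y_0]$, $t$ runs over an interval
$(0,t_0]$. By Lemma~\ref{L:scales}, $t_0\asymp\ell_{n+\kappa}(x)\asymp\ell_n(x)$. So \eqref{E:near}
shows that all of $\gamma_n(x)$ lies within distance $O(r_n(x))$ of $E$. As $\gamma_n(x)$ is
connected and $E$ has fewer than $d$ points, the lemma follows.
\end{proof}

\begin{lem}\label{L:area}
There is a sequence $\eps_n'\to0$, depending only on $d$, such that for all $x\in\RR$,
\[
r_n(x)\leq\eps_n',\qquad\sum_{j=1}^{q_{n+1}}r_n(g^{-j}(x))\lesssim\sqrt{q_{n+1}} .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{L:real}(a), each point $x+\ii y$ with $0<y\leq\ell_n(x)$ is near a point $\zeta$
with $\nu(I(\zeta))\leq2\tau_n$. Given $A$, we have $2\tau_n\leq\tau_{\kappa(A,d)}$ for
$n\geq\kappa(A,d)+2$. Lemma~\ref{L:room} then gives $A\,s(\zeta)\leq\operatorname{diam}W_0$. This
proves the first inequality.

For the second, let $x_j=g^{-j}(x)$, and choose $\zeta_j=x_j+\ii y_j$ with $0<y_j\leq\ell_n(x_j)$
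and $s(\zeta_j)=r_n(x_j)$. For a small constant $a>0$, the disk $B(\zeta_j,ay_j)$ projects to an
interval within combinatorial distance $\tau_n$ of $x_j$. The points $x_j$ are combinatorially
$\theta_n$-separated modulo $\ZZ$, so these disks have bounded overlap in $\HH/\ZZ$. By Koebe's
theorem, $\Psi$ maps them onto sets of area $\asymp r_n(x_j)^2$, inside a disk of bounded radius.
Hence $\sum_jr_n(x_j)^2\lesssim1$, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{P:Zakeri}}
Recall that $\rho(f)\asymp1$. The case of $q_0=1$ is trivial, so we consider $q=q_{n+1}$ with
$n\geq0$. Let
\[
D=K\cup\Psi\big(\{x+\ii y\mid0\leq2y\leq\dist(x,V_q)\}\big).
\]
This is a closed Jordan domain, made of $K$ and one triangle over each component $T$ of
$\RR\setminus V_q$, taken modulo $\ZZ$. For $1\leq j\leq q$ define $\phi_j:D\to\cc$ as
$(f|K)^{-j}$ on $K$, and as $\Psi\circ\Gamma_T\circ\Psi^{-1}$ on the triangle over $T$, where
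$\Gamma_T$ extends $g^{-j}|T$. Let $\phi_0$ be the identity. By Lemma~\ref{L:branches}(a), $\phi_j$
is continuous, also at the points of $\Psi(V_q)$. As $f^j\circ\phi_j$ is the identity, $\phi_j$ is
holomorphic in the interior of $D$.

Let $z=\Psi(x+\ii y)\in\partial D$, and let $v\in V_q$ be closest to $x$, so that $2y=|x-v|$.
Write $v_j=g^{-j}(v)$. We claim that
\begin{equation}\label{E:shadow}
|\phi_j(z)-b(v_j)|\lesssim r_n(v_j)\quad\text{for }0\leq j\leq q,\qquad
\text{where }b(t)=\Psi(t+\ii\ell_n(t)).
\end{equation}
Lemma~\ref{L:tail} applies to every $v_j$, and it gives the claim when $y=0$. If $y>0$, the
component $T\ni x$ has $\nu(T)\leq2\theta_n$. By Lemma~\ref{L:branches}(a) and
Proposition~\ref{P:qs}(a), $\phi_j(z)$ is the image under $\Psi$ of a point near
$v_j+\ii|g^{-j}(x)-v_j|$. Since $|g^{-j}(x)-v_j|\lesssim\ell_n(v_j)$, the claim follows from
\eqref{E:near} and Lemma~\ref{L:tail}.

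Next, if the combinatorial distance between $t$ and $t'$ modulo $\ZZ$ is at most $6\theta_n$, then
Lemma~\ref{L:real}(a) and \eqref{E:near} give
\begin{equation}\label{E:tops}
|b(t)-b(t')|\lesssim r_n(t).
\end{equation}
This applies to $v_0$ and $v_q$. With \eqref{E:shadow} and Lemma~\ref{L:area} we get
$|\phi_q(z)-z|\lesssim\eps_n'$ on $\partial D$. By the maximum principle the same holds on $K$,
which is the first inequality in \eqref{E:main}.

Now let $z'$ be another point of $\partial D$, with corresponding points $v_j'$. In the
combinatorial coordinate on $\RR/\ZZ$, each of the sequences $(v_j)_{j=1}^q$ and $(v_j')_{j=1}^q$
is within $\theta_{n+1}<1/q$ of a sequence of $q$ equally spaced points. So there is a permutation
$\sigma$ of $\{1,\dots,q\}$ for which $v_j$ and $v'_{\sigma(j)}$ are at combinatorial distance at
most $3/q<6\theta_n$ modulo $\ZZ$. By \eqref{E:shadow}, \eqref{E:tops} and Lemma~\ref{L:area},
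\[
\sum_{j=1}^q|\phi_j(z)-\phi_{\sigma(j)}(z')|
\lesssim\sum_{j=1}^q\big(r_n(v_j)+r_n(v_j')\big)\lesssim\sqrt q .
\]
All the points on the left lie in a disk of bounded radius about $0$. Hence the function
$S=\sum_{j=1}^q(\phi_j)^p$ satisfies $|S(z)-S(z')|\leq C^p\sqrt q$ on $\partial D\times\partial D$,
for a constant $C$. By the maximum principle this holds on $D\times D$. Take $z'=0$, where $S$
vanishes, and $z=f^q(w)$ with $w\in K$. This is the second inequality in \eqref{E:main}, at the
point $w$. \qed

\section{A maximum principle in the parameter space}\label{S:parameter}
In this section $d$ and a rotation number $\alpha$ of bounded type are fixed. For
$u\in\cc^{d-1}$ let
\[
f_u(z)=\ea\int_0^z\prod_{i=1}^{d-1}(1-u_it)\,dt,\qquad\Delta_u=\Delta(f_u),
\]
with $\Delta_0=\cc$. This family consists of all polynomials of degree at most $d$ which fix $0$
with multiplier $\ea$. The critical points of $f_u$ are the points $c_i=1/u_i$ with $u_i\neq0$.
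For $z\neq0$ we have $f_{zu}(w)=f_u(zw)/z$, and so $\Delta_{zu}=\Delta_u/z$.

\begin{lem}\label{L:continuity}
The sets $\ol{\Delta_u}$ and $\partial\Delta_u$ depend continuously on $u\neq0$ in the Hausdorff
metric.
\end{lem}

\begin{proof}
This is a known consequence of Theorem~\ref{T:Zhang}; compare \cite{Zh12}. Let $u^k\to u\neq0$,
and let $h_k:\DD\to\Delta_{u^k}$ be Riemann maps fixing $0$. The numbers $|h_k'(0)|$ are bounded
above by Koebe's theorem, and away from zero by Siegel's theorem. By Theorem~\ref{T:Zhang} the
$h_k$ extend to quasiconformal maps of $\hat\cc$ with a common bound on the dilatation. So a
subsequence converges uniformly on $\hat\cc$ to a homeomorphism $h$. This map linearizes $f_u$ on
$\DD$. Thus $h(\DD)$ is either $\Delta_u$ or a relatively compact subdisk of it. The second case
is impossible, because $h(\partial\DD)$ contains a critical point of $f_u$.
\end{proof}

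It follows that the set
\[
\X=\{u\in\cc^{d-1}\mid1\in\ol{\Delta_u}\}=\{zu\mid|u|=1,\ z\in\ol{\Delta_u}\}
\]
is compact. Let $\Zk$ be the set of $u\in\X$ for which $f_u$ is a Zakeri polynomial of degree $d$.

\begin{propo}\label{P:maximum}
Every polynomial $P$ on $\cc^{d-1}$ with $P(0)=0$ satisfies $\max_\X|P|=\sup_\Zk|P|$.
\end{propo}

\begin{proof}
Fix $\eps>0$, and let $u^0$ maximize $|P(u)|^2+2\eps|u|^2$ on $\X$. Then $u^0\neq0$. It is enough
to prove that $u^0\in\Zk$, and to let $\eps\to0$. The function
\[
\chi(u)=|P(u)|^2+2\eps|u|^2-\eps|u-u^0|^2
\]
is strictly plurisubharmonic, and attains its maximum on $\X$ only at $u^0$.

Suppose that $u^0\notin\Zk$. Then the set $S$ of indices $i$ with $c_i\in\partial\Delta_{u^0}$ has
at most $d-2$ elements. Let $M=\{u\mid u_i\neq0\text{ for all }i\in S\}$. By
Lemma~\ref{L:continuity} there is $m<\chi(u^0)$ such that every $u\in\X$ with $\chi(u)\geq m$ lies
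in $M$, and has on $\partial\Delta_u$ only critical points with index in $S$.

Consider the irreducible algebraic subvarieties $Y\subset M$ which are invariant under
multiplication by $\cc\setminus\{0\}$. Let $e(Y)$ be the number of $i\in S$ for which no relation
\begin{equation}\label{E:relation}
f_u^a(c_i)=f_u^b(c_i),\qquad a>b\geq0,
\end{equation}
holds identically on $Y$. Call $Y$ \textit{admissible} if $\dim Y\geq e(Y)+1$, and $\chi>m$
somewhere on $Y\cap\X$. The variety $M$ is admissible. Choose an admissible $Y$ with the least
value of $e(Y)$. The set $Y\cap\X\cap\{\chi\geq m\}$ is compact, so $\chi$ attains its maximum on
$Y\cap\X$ at some point $u^1$. By Theorem~\ref{T:Zhang} there is $i\in S$ with
$c_i\in\partial\Delta_{u^1}$. The orbit of $c_i$ is dense in this curve. Hence $e(Y)\geq1$ and
$\dim Y\geq2$.

We claim that the orbit of $c_i$ is infinite for all $u\in Y$ close to $u^1$. Otherwise some
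relation \eqref{E:relation} holds at a point $u'\in Y$ arbitrarily close to $u^1$. Let $Y'\ni u'$
be an irreducible component of the locus of this relation in $Y$. It is invariant under scaling,
$\dim Y'=\dim Y-1$, and $e(Y')\leq e(Y)-1$. By Lemma~\ref{L:continuity} there is
$z\in\ol{\Delta_{u'}}$ close to $1$. Then $zu'\in Y'\cap\X$ and $\chi(zu')>m$. So $Y'$ is
admissible, contrary to the choice of $Y$.

Since $\dim Y\geq2$, there is a small holomorphic disk $t\mapsto u(t)\in Y$, with $u(0)=u^1$,
which is not contained in the line $\cc u^1$. By the claim, the orbit of $c_i$ moves
holomorphically over this disk. By the $\lambda$-lemma \cite{MSS} the motion extends to
$\partial\Delta_{u^1}$, and it commutes with the dynamics. We obtain Jordan curves $\Sigma_t$,
each mapped homeomorphically onto itself by $f_{u(t)}$. For small $t$ the inside of $\Sigma_t$ is
a bounded invariant domain containing $0$, so it lies in $\Delta_{u(t)}$.

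If $1\in\Sigma_0$, let $z(t)$ be the motion of this point. If $1\in\Delta_{u^1}$, let $z(t)=1$. In
both cases $z(t)\in\ol{\Delta_{u(t)}}$ for small $t$. So $t\mapsto z(t)u(t)$ is a non-constant
holomorphic disk in $Y\cap\X$, on which $\chi$ has a maximum at $t=0$. This contradicts the strict
plurisubharmonicity of $\chi$.
\end{proof}

\begin{cor}\label{C:all}
The inequalities \eqref{E:main} hold on $\ol{\Delta(f)}$, with the same $C$ and $\eps_n$, for
every polynomial $f$ as in \eqref{E:f} whose rotation number is eventually golden.
\end{cor}

\begin{proof}
For $1\leq i\leq d-1$ consider the polynomials in $u$
\[
P(u)=u_i\big(f_u^{q_n}(1)-1\big),\qquad Q(u)=u_i^p\sum_{j=0}^{q_n-1}\big(f_u^j(1)\big)^p .
\]
As $\rho(f_u)=1/\max_i|u_i|$, Proposition~\ref{P:Zakeri} gives $|P|\leq\eps_n$ and
$|Q|\leq C^p\sqrt{q_n}$ on $\Zk$. By Proposition~\ref{P:maximum} these bounds hold on $\X$. If
$f=f_u$ and $z\in\ol{\Delta_u}$, then $zu\in\X$, and
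\[
P(zu)=u_i\big(f^{q_n}(z)-z\big),\qquad Q(zu)=u_i^p\sum_{j=0}^{q_n-1}\big(f^j(z)\big)^p .
\]
It remains to choose $i$ with $|u_i|=1/\rho(f)$.
\end{proof}

\section{Unique ergodicity}\label{S:ergodicity}
\subsection{The invariant continuum}
\begin{proof}[Proof of Theorems~\ref{T:main} and \ref{T:rates}]
Let $f$ be as in \eqref{E:f}. Choose eventually golden numbers $\alpha_k\to\alpha$, and put
$f_k=e^{2\pi(\alpha_k-\alpha)\ii}f$. These maps have the same critical points as $f$. For each $n$
and all large $k$, the numbers $\alpha_k$ and $\alpha$ have the same $q_n$. By
Corollary~\ref{C:all} with $n=0$ and $p=1$, the sets $\ol{\Delta(f_k)}$ lie in
$\ol{B(0,C\rho(f))}$. Pass to a subsequence along which they converge to a continuum $H_0$ in the
Hausdorff metric. Then $f(H_0)=H_0$, the set $H_0$ contains $0$ and a critical point $c$, and
\eqref{E:main} holds on $H_0$.

Let $H$ be the union of $H_0$ and the bounded components of its complement. By the maximum
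principle, $f(H)\subset H$ and \eqref{E:main} holds on $H$. The $p$-th Taylor coefficient of a
holomorphic function $\varphi$ on $B(0,2C\rho(f))$ has modulus at most
$(2C\rho(f))^{-p}\sup|\varphi|$. Summing \eqref{E:main} over $p\geq1$, we obtain the estimates of
Theorem~\ref{T:rates}.

Since $f^{q_n}$ tends to the identity on $H$, the map $f:H\to H$ is injective and has dense image.
So it is a homeomorphism, and every point of $H$ is recurrent. Integrating \eqref{E:main} and
letting $n\to\infty$, we see that every invariant probability $\mu$ on $H$ satisfies
\begin{equation}\label{E:moments}
\int\varphi\,d\mu=\varphi(0)\qquad\text{for every polynomial }\varphi .
\end{equation}
The average over a finite set other than $\{0\}$ does not have this property, as one sees by
interpolation. In particular, $0$ is the only periodic point in $H$.

Let $z\in H\setminus J(f)$. As $z$ is recurrent and is not an attracting periodic point, the
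classification of periodic Fatou components shows that it lies in a cycle of Siegel disks. The
Birkhoff averages of a polynomial along its orbit converge to the average over the centers of
these disks. By \eqref{E:moments}, the only center is $0$. Thus $H\subset J(f)\cup\Delta(f)$, and
in particular $c\in J(f)$.

So $H\cap J(f)$ is a non-empty compact invariant set. The Walsh--Lebesgue theorem
\cite[Ch.~II]{Ga} says that the real parts of polynomials are dense among the real continuous
functions on the boundary of any compact set with connected complement. We apply it to the filled
Julia set. It shows that at most one probability on $J(f)$ satisfies \eqref{E:moments}, and
$\mu_f$ does satisfy it. Therefore $f$ is uniquely ergodic on $H\cap J(f)$, with invariant
probability $\mu_f$.

In the linearizable case, $H$ then contains the support $\partial\Delta(f)$ of $\mu_f$, and so it
contains $\Delta(f)$. In both cases the interior of $H$ lies in the Fatou set. Hence this interior
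is $\Delta(f)$, and $\partial H=H\cap J(f)\ni c$.
\end{proof}

\subsection{Critical orbits and typical orbits}
\begin{proof}[Proof of Corollary~\ref{C:critical}]
The critical point $c\in\partial H$ is recurrent, and every orbit of a uniquely ergodic system is
equidistributed. This gives (a). In the linearizable case, $\partial\Delta(f)$ is a compact subset
of $\partial H\setminus\{0\}$ which $f$ maps onto itself. So the restriction of $f$ to it is a
uniquely ergodic homeomorphism without periodic points. A bounded component of
$\cc\setminus\ol{\Delta(f)}$ would lie in the interior of $H$, which is $\Delta(f)$. This gives
(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:quadratic}]
The only critical point of $P_\alpha$ lies in $\partial H$. So $\pc(P_\alpha)$ is a compact
invariant subset of $\partial H$, and it is uniquely ergodic. By a theorem of Lyubich \cite{Ly},
the $\omega$-limit set of almost every $z\in J(P_\alpha)$ is contained in $\pc(P_\alpha)$. For such
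$z$, any limit of the measures $\frac1N\sum_{j<N}\delta_{P_\alpha^j(z)}$ is invariant and carried
by $\pc(P_\alpha)$, and so it equals $\mu_{P_\alpha}$.
\end{proof}

\end{document}
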